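\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{construction}[prop]{Construction}
\newtheorem{nota}[prop]{Notation}
\newtheorem{eg}[prop]{Example}
\newtheorem*{remi}{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\crys}{\mathrm{crys}}
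\newcommand{\dR}{\mathrm{dR}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\GL}{GL}

\title{A classification of torsion in \'etale, crystalline and de Rham cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth proper formal scheme over the ring of integers of a $p$-adic field. In this article we determine exactly which triples of modules occur as the torsion in the \'etale, crystalline and de Rham cohomology of $X$ in one degree, as $X$, the field and the degree vary. In particular, crystalline and de Rham torsion are related only by their number of generators, and the inequalities of Bhatt--Morrow--Scholze are the only relations between \'etale and crystalline torsion. The three modules together satisfy further relations. The main step shows that every finitely generated $p$-power torsion $\Z_p[[u]]$-module becomes, after a Kummer extension, the full torsion submodule of a Breuil--Kisin cohomology group of a smooth projective scheme.
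\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$, with perfect residue field $k$ and absolute ramification index $e$, and put $W=W(k)$. A smooth proper formal $\OO_K$-scheme $X$ has three integral $p$-adic cohomology groups in each degree $i$: the \'etale cohomology of its geometric generic fibre, the crystalline cohomology of its special fibre, and its de Rham cohomology. They have the same rank; for the last two this is the theorem of Berthelot--Ogus \cite{BO}. Their torsion submodules can differ, and it is a basic problem of integral $p$-adic Hodge theory to say how.

To fix notation, write
\begin{equation}\label{eq:type}
\begin{gathered}
\HH^i_\et(X_C,\Z_p)_\tors\simeq\bigoplus_{j=1}^r\Z/p^{a_j},\qquad
\HH^i_\crys(X_k/W)_\tors\simeq\bigoplus_{j=1}^rW/p^{b_j},\\
\HH^i_\dR(X/\OO_K)_\tors\simeq\bigoplus_{j=1}^r\OO_K/p^{c_j}.
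\end{gathered}
\end{equation}
Here $0\leqslant a_1\leqslant\dots\leqslant a_r$ and $0<b_1\leqslant\dots\leqslant b_r$ are integers, $0<c_1\leqslant\dots\leqslant c_r$ are rational numbers, and $p^c$ stands for an element of $p$-adic valuation $c$. It is known that a single $r$ can be used (see \cite[Section 7]{CK}, or Proposition \ref{prop:minors}). We call any such triple of sequences $(a,b,c)$ a \emph{torsion type}. It is \emph{geometric} if \eqref{eq:type} holds for some $K$, $X$ and $i$.

Several restrictions are known. Bhatt--Morrow--Scholze \cite[Theorem 1.1]{BMS1} proved that
\begin{equation}\label{eq:BMS}
\textstyle\sum_j\min(a_j,n)\leqslant\sum_j\min(b_j,n)\qquad\text{for all integers }n\geqslant0,
\end{equation}
and \v{C}esnavi\v{c}ius--Koshikawa \cite[Section 7]{CK} proved the same with $c$ in place of $b$. The three sequences agree when $e$ and $i$ are small compared with $p$ (see \cite{Min,LL}), and Gabber--Li \cite{GL} bound $b_r-a_r$ in terms of $e$ and $i$. The relation between $b$ and $c$ was raised in \cite[Question 7.13]{CK}. Abhinandan--Youcis approached it through a Frobenius-twisted integral form of the Berthelot--Ogus isomorphism (see \cite{BiS} for a semistable analogue). They conjectured in \cite[Conjecture $\alpha$]{AY} that the lengths of the two torsion modules satisfy
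\begin{equation}\label{eq:AY}
\ell^i_\crys\leqslant\ell^i_\dR\leqslant e\cdot\ell^i_\crys .
\end{equation}
On the side of existence there are individual examples built from finite flat group schemes, such as those of \cite[Section 2]{BMS1} and \cite{LL}, and the example of Li--Petrov recorded in \cite{AY}.

Our main result finds all geometric torsion types. Put $A_j=a_1+\dots+a_j$, and define $B_j$ and $C_j$ in the same way.

\begin{thmi}\label{thm:A}
A torsion type $(a,b,c)$ is geometric if and only if there are finite multisets $T_1,\dots,T_r$ of positive rational numbers such that:
\begin{enumerate}
\item $T_j$ has $B_j-A_j$ elements, and their sum is $C_j-A_j$;
\item for every real $s>0$, the sequence given by $h_0(s)=0$ and
\[
h_j(s)=\min(1,s)\,A_j+\sum_{t\in T_j}\min(s,t)
\]
is convex, that is, $2h_j(s)\leqslant h_{j-1}(s)+h_{j+1}(s)$ for $0<j<r$.
\end{enumerate}
In that case one may take $K=\Q_p(p^{1/e})$ for some $e$, and $X$ projective with geometrically connected fibres.
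\end{thmi}

The criterion simplifies when part of the data is forgotten.

\begin{cori}\label{cor:B}\leavevmode
\begin{enumerate}
\item Every torsion type with $a=0$ is geometric. Thus crystalline and de Rham torsion satisfy no relation other than having the same number of generators.
\item A pair $(a,b)$ is part of a geometric torsion type if and only if it satisfies \eqref{eq:BMS}.
\item A triple $(x,y,z)\in\Z_{\geqslant0}\times\Z_{\geqslant0}\times\Q_{\geqslant0}$ occurs as $(\ell^i_\et,\ell^i_\crys,\ell^i_\dR/e)$ if and only if either $x=y=z$ or $x<\min(y,z)$.
\end{enumerate}
\end{cori}

For instance, the crystalline torsion can be $k$ while the de Rham torsion is $\OO_K/p^c$, for any rational $c>0$. So the second inequality in \eqref{eq:AY} fails, and no function of the crystalline torsion alone bounds $\ell^i_\dR/e$. Theorem \ref{thm:A} also gives relations which involve all three theories. The simplest is that $A_j=B_j$ if and only if $A_j=C_j$. Example \ref{eg:hidden} exhibits a less evident one.

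\begin{remi}
In Theorem \ref{thm:A} both $K$ and $i$ depend on the torsion type, and by \cite{GL} they cannot both be fixed. We do not classify the types which occur for a given $K$ or a given $i$. In particular we do not address the first inequality in \eqref{eq:AY}, which depends on $e$ and not only on the torsion type.
\end{remi}

\medskip\noindent\textbf{Realising modules in Breuil--Kisin cohomology.}
All three theories are specialisations of the Breuil--Kisin cohomology $\RG_\fS(X)$, a perfect complex over $\fS=W[[u]]$ (see \cite{BMS2,BS}). By a \emph{specialisation} we mean a ring map from $\fS$ to a discrete valuation ring $V$ in which $p\neq0$, and we set $\HH^i_V(X)=\HH^i(\RG_\fS(X)\otimes^{\mathrm L}_\fS V)$. Hodge--Tate cohomology and the twisted de Rham cohomologies of \cite{AY} are also of this form.

The existence half of Theorem \ref{thm:A} rests on the following result. For a uniformiser $\pi$ of $K$, put $K_m=K(\pi^{1/p^m})$. Base change from $K$ to $K_m$ replaces an $\fS$-module $N$ by its Frobenius twist $N^{(m)}=N\otimes_{\fS,\phi^m}\fS$.

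\begin{thmi}\label{thm:C}
Suppose that $k=\F_p$, and let $N$ be any finitely generated $\fS$-module killed by a power of $p$. For every $m\gg0$ there are an integer $i$ and a smooth projective $\OO_{K_m}$-scheme $X$, with geometrically connected fibres of dimension $\delta$, such that
\[
\HH^{2\delta+1-i}_\fS(X)_\tors\simeq N^{(m)},\qquad \HH^i_V(X)_\tors\simeq N^{(m)}\otimes_\fS V
\]
for every specialisation $V$. Moreover, $\HH^j_V(X)$ is torsion-free for $j<i$.
\end{thmi}

No Frobenius structure on $N$ is assumed. For Theorem \ref{thm:A} it is essential that $N^{(m)}$ accounts for all of the torsion. Propositions \ref{prop:minors} and \ref{prop:ideals} describe the possible functions $V\mapsto N\otimes_\fS V$, so the method treats all specialisations at once.

\medskip\noindent\textbf{Outline of the construction.}
We first present $N^{(m)}$ by tensor powers of the homology of an abelian scheme $\mc A$ (Section \ref{s:presentation}). Over a highly ramified base, a suitable diagram of finite flat group schemes determines the coordinate $u$ modulo $p$ and a large power of $u$. This determines $u^{p^m}$ closely enough to recover $N^{(m)}$, which therefore depends equivariantly on finitely many endomorphisms of $\HH_1(\mc A)$. Invariant theory then supplies the presentation (Appendix \ref{app}). Here we borrow from representation theory the device of tensoring with Steinberg modules, as used for example in \cite[Theorem 3.3.1]{CEH}.

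We then turn the presentation into a variety (Section \ref{s:geometry}). A blow-up converts it into cup product with a first Chern class. Extracting a $p$-power root of the line bundle makes the cokernel of this cup product appear in cohomology. Finally we cut by hypersurfaces, in the manner of Godeaux--Serre \cite{Ser58} (cf.\ \cite{ABM,LL}).

\medskip\noindent\textbf{Global notation and conventions.}
\begin{itemize}
\item $C$ is a completed algebraic closure of $K$, and $E\in W[u]$ is the minimal polynomial of $\pi$.
\item $\phi$ is the Frobenius lift on $\fS$ with $\phi(u)=u^p$, and $\mf m=(p,u)$.
\item A \emph{torsion module} is a finitely generated $\fS$-module killed by a power of $p$.
\item When $k=\F_p$, cohomology over $\OO_{K_m}$ is taken relative to the prism $(\fS,\phi^m(E))$.
\item Breuil--Kisin twists are trivialised, as only underlying $\fS$-modules matter to us.
\end{itemize}

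\section{Preliminaries on Breuil--Kisin cohomology}

This section lists the known results that we use.

\subsection{Comparison theorems}
For a smooth, quasi-compact and separated (formal) $\OO_K$-scheme $X$, let $\RG_\fS(X)$ be the prismatic cohomology of its $p$-adic completion relative to $(\fS,E)$, with cohomology groups $\HH^j_\fS(X)$. The following facts are in \cite[Theorem 1.8]{BS}, \cite[Theorem 1.2]{BMS2} and \cite[Theorem 1.8 and Proposition 4.3]{BMS1}.
\begin{enumerate}
\item[(P1)] $\RG_\fS(X)$ is derived $\mf m$-complete and satisfies Zariski descent. Naturally in $X$, one has $\phi^*\RG_\fS(X)\otimes^{\mathrm L}_\fS k\simeq\RG_\dR(X_k/k)$.
\item[(P2)] If $X$ is proper, then $\RG_\fS(X)$ is perfect and each $\HH^j_\fS(X)[1/p]$ is free. The base changes of $\phi^*\RG_\fS(X)$ to $\fS/u$ and to $\fS/E$ compute crystalline and de Rham cohomology. The cohomology of its base change to $\fS_{(p)}$ has the same elementary divisors as \'etale cohomology.
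\end{enumerate}
We also use first Chern classes and the projective bundle formula \cite[Sections 7.5 and 9.1]{BL}. For $X$ proper of pure relative dimension $\delta$, we use Poincar\'e duality $\RG_\fS(X)^\vee\simeq\RG_\fS(X)[2\delta]$ (see \cite{Tan}).

A derived $\mf m$-complete complex lies in $D^{\geqslant\mu}$ as soon as its derived reduction modulo $\mf m$ does, because it is a derived limit of finite extensions of that reduction. Together with (P1), this gives the K\"unneth formula for proper $X$, and the following.

\begin{lem}\label{lem:hodge}
If a morphism induces isomorphisms on the Hodge cohomology of the special fibres in total degrees $\leqslant\mu$, then it induces isomorphisms on $\HH^j_\fS$ for $j<\mu$.
\end{lem}

We shall twice need to perturb a presentation.

\begin{lem}\label{lem:perturb}
Let $\Psi,\Psi'\colon F\to F'$ be maps of finite free $\fS$-modules. If $p^\nu$ kills $\coker\Psi$ and $\Psi\equiv\Psi'\bmod p^{\nu+1}$, then $\Psi$ and $\Psi'$ have the same image.
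\end{lem}
\begin{proof}
We have $(\Psi-\Psi')(F)\subseteq p\Psi(F)$, and Nakayama's lemma applies.
\end{proof}

\subsection{Abelian schemes and finite flat group schemes}
When all $\HH^j_\fS(X)$ are free, we write $\HH_j(X)$ for their duals. This applies to abelian schemes (see \cite[Section 4.5]{ALB}). An endomorphism of an abelian scheme $\mc A$ commutes with Frobenius, so its trace on $\HH_1(\mc A)$ lies in $\fS^{\phi=1}=\Z_p$.

Let $\mathbf{Mod}^\varphi_e$ be the category of finite free $k[[u]]$-modules $L$ with a $\phi$-semilinear endomorphism $\varphi$ whose image generates a submodule containing $u^eL$.
\begin{enumerate}
\item[(P3)] There is an equivalence $H\mapsto\mathbb D(H)$ from finite flat commutative $\OO_K$-group schemes killed by $p$ to $\mathbf{Mod}^\varphi_e$. If $H$ is a closed subgroup of an abelian scheme $\mc A$, then $\mathbb D(H)\simeq\coker(\HH_1(\mc A)\to\HH_1(\mc A/H))$ as $\fS$-modules, naturally in the pair $(\mc A,H)$.
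\end{enumerate}
This is the covariant form of Kisin's classification \cite[Theorem 2.3.5]{Kis}. See \cite{Kim,Lau,Liu} for $p=2$, and \cite[Sections 4.5 and 5.2]{ALB} for the comparison with prismatic cohomology. By Raynaud's theorem \cite[Th\'eor\`eme 3.1.1]{BBM}, every such $H$ embeds in an abelian scheme.

\section{Torsion types and ideals of minors}

In this section we prove that the conditions in Theorem \ref{thm:A} are necessary, and we deduce their sufficiency from Theorem \ref{thm:C}.

\subsection{Convex sequences of ideals}

\begin{defn}
Let $I_0=\fS,I_1,\dots,I_r$ be ideals of $\fS$, each containing a power of $p$. We call $I_\bullet$ \emph{convex} if, for every specialisation $V$ with valuation $v$, the sequence $j\mapsto v(I_j)$ is convex. We then set
\[
V(I_\bullet)=\textstyle\bigoplus_{j=1}^rI_{j-1}V/I_jV .
\]
\end{defn}

\begin{prop}\label{prop:minors}
For every smooth proper $X$ and every $i$, there is a convex sequence $I_\bullet$, with $I_j\subseteq\mf m$ for $j>0$, such that $\HH^i_V(X)_\tors\simeq V(I_\bullet)$ for all specialisations $V$.
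\end{prop}
\begin{proof}
Represent $\RG_\fS(X)$ by a bounded complex of finite free modules whose differentials vanish modulo $\mf m$. Let $\Phi$ be the differential into degree $i$, let $r$ be its rank, and let $I_j$ be its ideal of $j\times j$ minors. By (P2), $\Phi$ has constant rank on $\Spec\fS[1/p]$, so $I_j$ contains a power of $p$ for $j\leqslant r$. The torsion of $\HH^i_V(X)$ is that of $\coker(\Phi\otimes V)$, and the claims follow from the Smith normal form.
\end{proof}

Convexity is the only restriction imposed by linear algebra.

\begin{prop}\label{prop:ideals}
For every convex sequence $I_\bullet$ there is a torsion module $N$ such that $N\otimes_\fS V\simeq V(I_\bullet)$ for all specialisations $V$.
\end{prop}
\begin{proof}
Choose a non-empty sequence of blow-ups of closed points $Y\to\Spec\fS$ which makes every $I_j$ invertible, and write $I_j\OO_Y=\OO(-D_j)$. We have $\HH^0(Y,\OO)=\fS$ and $\HH^1(Y,\OO)=0$. Put $\Delta_j=D_j-D_{j-1}$. Convexity at the codimension one points of $Y$ gives $0\leqslant\Delta_1\leqslant\dots\leqslant\Delta_r$.

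By Lemma \ref{lem:flag} below, $\OO_Y^r$ has a full flag of subbundles $F_j$ with $\det F_j\simeq\OO(D_j)$ for $j<r$. Set
\[
\mc K=\textstyle\sum_{j=1}^rF_j(-\Delta_j)\subseteq\OO_Y^r .
\]
In a local basis adapted to the flag, $\mc K=\bigoplus_j\OO(-\Delta_j)$. The flag induces a filtration of $\mc K$ with graded pieces $(F_j/F_{j-1})(-\Delta_j)$. These are $\OO_Y$ for $j<r$, and $\OO(-D_r)$ for $j=r$. Since $\HH^1(Y,\OO)=0$ and $\OO(-D_r)$ is globally generated, $\mc K$ is globally generated. Hence $N=\fS^r/\HH^0(Y,\mc K)$ pulls back to $\OO_Y^r/\mc K$, which is locally $\bigoplus_j\OO_{\Delta_j}$. In particular $N[1/p]=0$. Every specialisation lifts to $Y$ by the valuative criterion, so $N\otimes V\simeq V(I_\bullet)$.
\end{proof}

\begin{lem}\label{lem:flag}
Let $Y$ be as above, and let $\mc P_1,\dots,\mc P_{r-1}$ be globally generated line bundles on $Y$. Then $\OO_Y^r$ has a full flag of subbundles $F_j$ with $\det F_j\simeq\mc P_j^{-1}$ for $0<j<r$.
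\end{lem}
\begin{proof}
First consider a projective line over a field, with coordinate $z$, and integers $d_1,\dots,d_{r-1}\geqslant0$. Define a vector bundle $F$ by local bases as follows. On $\mathbb G_m$ the basis is $e_1,\dots,e_r$. At $0$, replace $e_j$ by $e_j+z^{-d_j}e_{j+1}$ for each odd $j<r$. At $\infty$, replace $e_j$ by $e_j+z^{d_j}e_{j+1}$ for each even $j<r$. The subspaces $\langle e_j,\dots,e_r\rangle$ give a filtration of $F$ with trivial graded pieces, so $F$ is trivial. Let $F_j$ be the subbundle generically spanned by $e_1,\dots,e_j$. The rational section $e_1\wedge\dots\wedge e_j$ of $\det F_j$ has a pole of order $d_j$ at one of $0$ and $\infty$, and no other zeros or poles. So $\deg F_j=-d_j$.

Next let $Y_0$ be the reduced closed fibre of $Y$. It is a tree of projective lines over finite extensions of $k$, meeting transversally. Its components can be ordered so that each one after the first meets the union of its predecessors in one point, which is rational over its own field of constants. Indeed, this property survives a blow-up: put the new component last if a smooth point was blown up, and just before the later of the two branches if a node was blown up. It follows that line bundles on $Y_0$ are determined by their degrees on the components. It also follows that flags chosen on the components can be glued, after moving them one at a time by constant matrices. This proves the analogue of the lemma on $Y_0$.

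Finally, put $\mc P_0=\mc P_r=\OO_Y$. Coherent sheaves on $Y$ have no $\HH^2$, so extension classes of vector bundles lift from $Y_0$ to $Y$. We may therefore lift the flag on $Y_0$ step by step to a filtered bundle $F$ on $Y$ with graded pieces $\mc P_{j-1}\otimes\mc P_j^{-1}$. A bundle which is trivial on the exceptional curve of a point blow-up is trivial on all its infinitesimal neighbourhoods, and so descends by the theorem on formal functions. Thus $F$ descends to the local ring $\fS$ and is trivial.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

\emph{Necessity.} We use monomial valuations, much as \cite[Section 2]{GL} does for annihilator ideals, but in the regular parameters $(u,E)$. Let $I_\bullet$ be the extension along $\phi$ of the sequence in Proposition \ref{prop:minors}; it is again convex. By (P2), the $p$-adic valuations of $I_j$ in $\fS_{(p)}$, $\fS/u$ and $\fS/E$ are $A_j$, $B_j$ and $C_j$. Write $I_j=p^{A_j}J_j$.

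Every element of $\fS$ is uniquely a series $\sum[x_{\alpha\beta}]u^\alpha E^\beta$ with Teichm\"uller coefficients. For $s>0$, let $v_s$ be the valuation which sends it to the least value of $\alpha/e+\beta s$ with $x_{\alpha\beta}\neq0$. As $p$ is a unit multiple of $E-u^e$, we have $v_s(p)=\min(1,s)$.

The function $s\mapsto v_s(J_j)$ is the minimum of finitely many functions $\alpha/e+\beta s$. It is therefore concave and piecewise linear, with integer slopes and rational breakpoints. For small $s$ the minimum is attained at a term with $\alpha=0$, and reduction modulo $u$ shows that it equals $(B_j-A_j)s$. For large $s$ it is attained at a term with $\beta=0$, and reduction modulo $E$ shows that it equals $C_j-A_j$.

Let $T_j$ be the multiset of breakpoints, each counted as often as the slope drops there. Then $v_s(J_j)=\sum_{t\in T_j}\min(s,t)$, so (1) holds and $h_j(s)=v_s(I_j)$. For rational $s$ the valuation ring of $v_s$ is a specialisation. This gives (2) for rational $s$, and hence for all $s$.

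\smallskip
\emph{Sufficiency, granting Theorem \ref{thm:C}.} Take $k=\F_p$. Choose $e_0\geqslant1$ with $e_0T_j\subseteq\Z$ for all $j$, and set
\[
E_0=u^{e_0}-p,\qquad I_j=p^{A_j}\prod_{t\in T_j}(E_0,u^{e_0t}).
\]
We check that $I_\bullet$ is convex. Let $v$ be the valuation of a specialisation. If $v(u)=0$ or $v(E_0)=0$, then $v(I_j)=A_jv(p)$. If $u$ maps to zero, then $v(I_j)=B_jv(p)$, and if $E_0$ maps to zero, then $v(I_j)=C_jv(p)$. These sequences are convex. In the remaining case, rescale $v$ so that $v(u^{e_0})=1$, and put $s=v(E_0)$. Then $v(p)\geqslant\min(1,s)$, and
\[
v(I_j)=h_j(s)+\big(v(p)-\min(1,s)\big)A_j
\]
is a sum of two convex sequences.

By Proposition \ref{prop:ideals} there is a torsion module $N$ whose base changes to $\fS_{(p)}$, $\fS/u$ and $\fS/E_0$ have elementary divisors $a$, $b$ and $c$. Apply Theorem \ref{thm:C} to $N$ and the field defined by $E=\phi(E_0)$. We obtain $X$ over $\OO_{K_m}=\fS/\phi^{m+1}(E_0)$. Its three torsion modules are computed by the base changes of $N^{(m+1)}$ to $\fS_{(p)}$, $\fS/u$ and $\fS/\phi^{m+1}(E_0)$. Hence its torsion type in degree $i$ is $(a,b,c)$. \qed

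\subsection{Consequences and examples}

\begin{proof}[Proof of Corollary \ref{cor:B}]
For (1), let $T_j$ consist of $b_l$ copies of $c_l/b_l$ for each $l\leqslant j$. Then $h_j(s)-h_{j-1}(s)=\min(sb_j,c_j)$ is non-decreasing in $j$.

For (2), note that $\sum_l\min(a_l,n)=\min_j(A_j+(r-j)n)$, and that each $j$ attains this minimum for some integer $n\geqslant0$. The same holds for $b$. So \eqref{eq:BMS} is equivalent to $A_j\leqslant B_j$ for all $j$, which is necessary by Theorem \ref{thm:A}. Conversely, take $c=b$ and let $T_j$ consist of $B_j-A_j$ copies of $1$. Then $h_j(s)=\min(1,s)B_j$.

For (3), the condition is necessary because $T_r$ is empty exactly when its sum is zero. It is sufficient because convexity is vacuous for $r\leqslant1$.
\end{proof}

\begin{eg}\label{eg:hidden}
Let $a=(0,1)$, $b=(1,1)$ and $c=(2,2)$. Any two of these sequences occur together, by the proof of Corollary \ref{cor:B}, and $A_j<\min(B_j,C_j)$ for $j=1,2$. Condition (1) of Theorem \ref{thm:A} forces $T_1=\{2\}$ and $T_2=\{3\}$. Then $h_1(2)=2$ and $h_2(2)=3$, which violates (2). So the torsion modules $\Z/p$, $k^2$ and $(\OO_K/p^2)^2$ never occur together.
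\end{eg}

\begin{eg}
Apply Theorem \ref{thm:C} with $E=u^p-p$ and $N=\fS/(p^2,u-p)$. In degree $i$ the \'etale cohomology of $X$ is torsion-free, and the crystalline torsion is $\F_p$. The $n$-twisted de Rham cohomology of \cite{AY} is the specialisation along $\phi^{n+1}$ followed by $\fS\to\OO_{K_m}$, so its torsion is $\OO_{K_m}/(p^2,p^{p^n}-p)$. This is $\OO_{K_m}/p^2$ for $n=0$ and $\OO_{K_m}/p$ for $n\geqslant1$. Thus the monotonicity (L2) proposed in \cite[Section 4.4]{AY} can fail.
\end{eg}

\section{Presenting torsion modules by abelian schemes}\label{s:presentation}

The rest of the article proves Theorem \ref{thm:C}. In this section we show that $N^{(m)}$ is the first non-zero cokernel in homology of a morphism of smooth projective schemes.

\begin{nota}
From now on $k=\F_p$. We fix a torsion module $N$ and $\nu\geqslant1$ with $p^\nu N=0$, and we put $S=\fS/p^\nu$.
\end{nota}

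\subsection{Changing the coordinate}
For non-zero-divisors $v,v'$ in a $\Z/p^\nu$-algebra $R$, write $v\sim_\kappa v'$ if $v'=v(1+v^\kappa z)$ with $z\in R$ and $1+v^\kappa z\in R^\times$. This is an equivalence relation, and $z$ is unique.

\begin{lem}\label{lem:glue}
There are $\kappa\geqslant1$ and a finitely generated $(\Z/p^\nu)[u]$-module $N'$ with $N'\otimes S\simeq N$ which have the following property. Write $N(v)$ for the base change of $N'$ along $u\mapsto v\in R$. For $v\sim_\kappa v'$ there are isomorphisms $\epsilon_{v,v'}\colon N(v)\to N(v')$ which satisfy $\epsilon_{v',v''}\epsilon_{v,v'}=\epsilon_{v,v''}$, and which commute with ring maps under which $v$ remains a non-zero-divisor.
\end{lem}
\begin{proof}
The ring $S[1/u]$ is Artinian local with maximal ideal $(p)$. So $N[1/u]\simeq\Gamma\otimes S[1/u]$ for a finite $\Z/p^\nu$-module $\Gamma$. Clearing denominators gives an injection $\Gamma\otimes S\to N$ whose cokernel $Q$ is killed by some $u^\kappa$. Multiplication by $u^\kappa$ maps $N$ to $\Gamma\otimes S$, and induces a map $Q\to\Gamma\otimes S/u^\kappa$. By the five lemma, $N$ is the fibre product of $\Gamma\otimes S$ and $Q$ over $\Gamma\otimes S/u^\kappa$. Define $N'$ by the same fibre product with $\Gamma[u]$ in place of $\Gamma\otimes S$.

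If the map $(\Z/p^\nu)[u]\to R$ given by $v$ is flat, then $N(v)$ is the fibre product of
\[
\Gamma\otimes R\longrightarrow\Gamma\otimes R/v^\kappa\longleftarrow Q\otimes_{\Z[u]}R/v^\kappa .
\]
This diagram depends only on the ideal $(v^\kappa)$ and on the class of $v$ modulo that ideal. It is thus the same for $v'$ as for $v$. This defines $\epsilon_{v,v'}$, with the required properties, whenever all the maps involved are flat.

The universal pair $v\sim_\kappa v'$ lives on $(\Z/p^\nu)[v,z,(1+v^\kappa z)^{-1}]$. There $v$ defines a flat map. So does $v'$, because $(v,z)\mapsto(v',-z(1+v^\kappa z)^{-\kappa-1})$ is an involution. By base change, all three maps are flat for the universal chain $v\sim_\kappa v'\sim_\kappa v''$. The general case follows by pullback from these universal ones.
\end{proof}

\begin{nota}\label{nota:m}
Fix $\kappa$ and $N'$ as in Lemma \ref{lem:glue}, and put $d=\kappa p^{\nu-1}$. Fix any $m\geqslant\nu-1$ with $ep^m\geqslant d+p(d+1)$. All group schemes and abelian schemes below are over $\OO_{K_m}$, whose ramification index is $ep^m$.
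\end{nota}

\begin{lem}\label{lem:teich}
Let $\mf n$ be an ideal of a ring $R$ with $p\in\mf n$ and $\mf n^\nu=0$. For $t\in R/\mf n$, the element $\langle t\rangle=\tilde t^{\,p^m}$ does not depend on the lift $\tilde t\in R$. If $t'=t(1+t^dz)$ with $1+t^dz$ a unit, then $\langle t'\rangle=\langle t\rangle(1+\langle t\rangle^\kappa z')$ for some $z'$, with the last factor a unit.
\end{lem}
\begin{proof}
Elements congruent modulo $\mf n$ have $p^j$-th powers congruent modulo $\mf n^{j+1}$. This gives the first claim. It also gives $(1+y)^{p^m}=(1+y^{p^{m-\nu+1}})^{p^{\nu-1}}$ for all $y\in R$. For $y=\tilde t^{\,d}\tilde z$, the element $y^{p^{m-\nu+1}}$ is a multiple of $\langle t\rangle^\kappa$.
\end{proof}

\subsection{An abelian scheme which records the coordinate}

\begin{construction}\label{const:diagram}
Let $L_0=k[[u]]\ell_0$ with $\varphi(\ell_0)=u^d\ell_0$. For $0\leqslant j\leqslant d+1$, put $\ell_j=u^j\ell_0$ and $L_j=k[[u]]\ell_j$, so that $\varphi(\ell_j)=u^{d+(p-1)j}\ell_j$. For $j,s\geqslant1$ with $j+s\leqslant d+1$, put
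\[
L_{j,s}=\{(x\ell_0,y\ell_j):x\equiv y\bmod u^s\}\subseteq L_0\oplus L_j .
\]
This is stable under $\varphi$ because $s\leqslant d$. The span of $\varphi(L_{j,s})$ contains $u^{ps+d+(p-1)j}(L_0\oplus L_j)$. By the choice of $m$, all $L_j$ and $L_{j,s}$ therefore lie in $\mathbf{Mod}^\varphi_{ep^m}$. Consider the finite diagram formed by the inclusions $L_{j+1}\to L_j$ and the exact sequences
\begin{equation}\label{eq:ses}
0\to L_{j+s}\to L_{j,s}\to L_0\to0,\qquad 0\to L_s\to L_{j,s}\to L_j\to0 .
\end{equation}
By (P3), the direct sum of its objects is $\mathbb D(H)$ for a group scheme $H$. Let $\Sigma\subseteq\End(H)$ consist of the identity, the projectors onto the summands, and the arrows of the diagram.

Embed $H$ in an abelian scheme $\mc A_0$. Embed it in $\mc A_1=\mc A_0^\Sigma$ by $x\mapsto(\sigma x)_{\sigma\in\Sigma}$. The $\sigma$-th projection $\mc A_1\to\mc A_0$ restricts to $\sigma$ on $H$, and so induces a map $\mc A_1/H\to\mc A_0/H$. Put
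\[
\mc A=\mc A_0\times\mc A_0/H\times\mc A_1\times\mc A_1/H .
\]
Let $f_1,\dots,f_w\in\End(\mc A)$ be given by the four projectors, the two quotient maps, the projections $\mc A_1\to\mc A_0$, and the induced maps $\mc A_1/H\to\mc A_0/H$.
\end{construction}

Choose an isomorphism $\HH_1(\mc A)\simeq\Lambda\otimes_{\Z_p}\fS$ with $\Lambda$ finite free over $\Z_p$. Let $\mc R$ be the coordinate ring of the affine space $\End(\Lambda)^w$, on which the group scheme $G=\GL(\Lambda)$ acts by conjugation. The matrices of the $f_j$ define a ring map $\mc R\to\fS$.

\begin{prop}\label{prop:equivariant}
There is a finitely generated $G$-equivariant $\mc R$-module $\mc M$, on which the centre of $G$ acts trivially, such that $\mc M\otimes_{\mc R}\fS\simeq N^{(m)}$.
\end{prop}
\begin{proof}
\emph{Step 1: the orbit closure.} Let $\mc U\subseteq\Spec\mc R$ be the scheme-theoretic image of the orbit map $G\times\Spec S\to\Spec\mc R$. Its coordinate ring is a subring of $\OO(G)\otimes S$, which is flat over $\Z/p^\nu$ and is a domain modulo $p$. Let $\mf n$ be the ideal of functions on $\mc U$ which become divisible by $p$ in $\OO(G)\otimes S$. Then $\mf n$ is prime, $p\in\mf n$, $\mf n^\nu=0$, and every function outside $\mf n$ is a non-zero-divisor. Thus $\mc U_\red$ is integral, and it is the scheme-theoretic image of $G\times\Spec k[[u]]$. As $G$ is flat, both $\mc U$ and $\mc U_\red$ are $G$-stable.

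Let $x_0\in\mc U$ be the image of the closed point of $\Spec S$. We shall freely replace $\mc U$ by $G$-stable open neighbourhoods of $x_0$. The orbit map factors through each of them.

\smallskip
\emph{Step 2: spreading out the diagram.} Since $G\times\Spec k[[u]]\to\mc U_\red$ is dominant, we have the following.
\begin{enumerate}
\item[(i)] Suppose that an equivariant coherent sheaf on $\mc U_\red$ pulls back to a free $k[[u]]$-module. Then its generic rank equals its rank at $x_0$, so it is a vector bundle after shrinking $\mc U$.
\item[(ii)] Two equivariant maps of vector bundles on $\mc U_\red$ which agree over $k[[u]]$ are equal.
\end{enumerate}

On $\mc U$ the universal endomorphisms satisfy all the relations with integer coefficients that the $f_j$ satisfy. So the two quotient maps define maps between direct summands of $\Lambda\otimes\OO_{\mc U_\red}$. Let $\mc H_0$ and $\mc H_1$ be their cokernels. Each $\sigma\in\Sigma$ gives an equivariant map $\mc H_1\to\mc H_0$, which by (P3) pulls back to $\mathbb D(\sigma)$ over $k[[u]]$. After shrinking, $\mc H_0$ and $\mc H_1$ are vector bundles by (i), and the map for $\sigma=1$ is an isomorphism.

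We thus obtain endomorphisms of $\mc H_0$ indexed by $\Sigma$. By (ii) they satisfy the same relations as the elements of $\Sigma$. Splitting $\mc H_0$ by the projectors, we get a diagram of equivariant vector bundles $\mc L_j$ and $\mc L_{j,s}$ on $\mc U_\red$ which pulls back to that of Construction \ref{const:diagram}. The analogues of \eqref{eq:ses} are complexes which are exact on the fibre at $x_0$. After shrinking again, they are exact.

\smallskip
\emph{Step 3: an approximate coordinate.} The maps $\mc L_{j+1}\to\mc L_j$ are non-zero maps of line bundles on an integral scheme, so they are injective. The two exact sequences give equivariant isomorphisms
\begin{equation}\label{eq:quotients}
\mc L_0/\mc L_s\simeq\mc L_{j,s}/(\mc L_s+\mc L_{j+s})\simeq\mc L_j/\mc L_{j+s},
\end{equation}
which over $k[[u]]$ send $\ell_0$ to $\ell_j$. Let $\mc I$ be the $G$-stable invertible ideal with $\mc L_1=\mc I\mc L_0$. Taking $s=1$ in \eqref{eq:quotients} and comparing annihilators, we find that $\mc L_j=\mc I^j\mc L_0$ for all $j\leqslant d+1$. The case $(j,s)=(1,d)$ is then multiplication by a $G$-invariant generator $\bar t$ of $\mc I/\mc I^{d+1}$.

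Call a local generator of $\mc I$ \emph{admissible} if it lifts $\bar t$. Admissible generators exist locally, and any two differ by a unit of the form $1+t^dz$, where $t$ is one of them. An admissible generator near $x_0$ maps to an element of $u(1+u^dk[[u]])$.

\smallskip
\emph{Step 4: the module.} For admissible $t$, the local function $\langle t\rangle$ on $\mc U$ is a non-zero-divisor. By Lemma \ref{lem:teich}, any two of these functions are equivalent under $\sim_\kappa$. By Lemma \ref{lem:glue}, the modules $N(\langle t\rangle)$ glue to a coherent sheaf $\mc N$ on $\mc U$. The same two lemmas show that its pullback to $S$ is $N(u^{p^m})=N^{(m)}$.

The action and projection maps $G\times\mc U\to\mc U$ are flat. Since $\bar t$ is invariant, Lemma \ref{lem:teich} shows that the pullbacks of the functions $\langle t\rangle$ along these two maps are equivalent under $\sim_\kappa$. So the isomorphisms $\epsilon$ make $\mc N$ equivariant, the cocycle condition being their transitivity. The centre acts trivially on $\mc U$ and $\epsilon_{v,v}$ is the identity, so the centre acts trivially on $\mc N$.

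As $\mc U$ is quasi-affine, $\mc N$ is generated by finitely many global sections. They lie in a $G$-submodule of $\Gamma(\mc U,\mc N)$ which is finitely generated over $\Z_p$ (see \cite[Section 1.5]{Ser68}). Let $\mc M$ be its $\mc R$-span. Then $\mc M$ restricts to $\mc N$ on $\mc U$ and is killed by $p^\nu$, so $\mc M\otimes_{\mc R}\fS\simeq N^{(m)}$.
\end{proof}

\subsection{The presentation}

\begin{prop}\label{prop:morphism}
There are an abelian scheme $P$, a finite disjoint union $Z$ of abelian schemes, a morphism $f\colon Z\to P$ and an integer $n\geqslant1$ such that $f_*\colon\HH_j(Z)\to\HH_j(P)$ is surjective for $j<n$ and has cokernel $N^{(m)}$ for $j=n$.
\end{prop}
\begin{proof}
Apply Proposition \ref{prop:tensor} to the module $\mc M$ of Proposition \ref{prop:equivariant}. Let $n$ be the resulting integer, and put $\mathsf T=\HH_1(\mc A)^{\otimes n}$. Call an endomorphism of $\mathsf T$ \emph{elementary} if it has the form $\tau\circ(g_1\otimes\dots\otimes g_n)$, with $\tau$ a permutation of the factors and $g_l\in\End(\mc A)$. Integer multiples of elementary maps are elementary.

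Traces of endomorphisms of $\mc A$ lie in $\Z_p$. So base change to $\fS$ gives a presentation
\[
\mathsf T^{r_1}\to\mathsf T^{r_0}\to N^{(m)}\to0
\]
whose entries are $\Z_p$-linear combinations of elementary maps. By Lemma \ref{lem:perturb} we may take the coefficients in $\Z$. Then, for some $l$, each entry is a sum of $l$ elementary maps. The matrix therefore lifts along the summation map $\mathsf T^{lr_0}\to\mathsf T^{r_0}$ to a matrix with elementary entries. The kernel of the summation map is the image of a matrix with entries $0,\pm1$. Adjoining the columns of that matrix, we may assume that all entries of the presentation are elementary.

An elementary map is induced by an endomorphism of $\mc A^n$ on the K\"unneth quotient $\mathsf T$ of $\HH_n(\mc A^n)$, the sign of $\tau$ being absorbed in $g_1$. So each column of the presentation defines a morphism from $\mc A^n$ to $P=(\mc A^n)^{r_0}$. Let $Z_1$ be the disjoint union of these $r_1$ copies of $\mc A^n$. Let $Z_2$ be the disjoint union of all the abelian subschemes of $P$ obtained by setting one coordinate to zero in each of the $r_0$ blocks.

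The cokernel of $\HH_*(Z_2)\to\HH_*(P)$ is the sum of those K\"unneth components in which some block has positive degree in all $n$ of its factors. It vanishes in degrees below $n$, and it equals $\mathsf T^{r_0}$ in degree $n$. The image of $\HH_n(Z_1)$ in $\mathsf T^{r_0}$ is that of $\mathsf T^{r_1}$. Hence $Z=Z_1\sqcup Z_2$ has the required property.
\end{proof}

\section{From presentations to projective schemes}\label{s:geometry}

In this section we build the scheme of Theorem \ref{thm:C} from the morphism $f\colon Z\to P$ of Proposition \ref{prop:morphism}.

\begin{nota}
We write $\HH^*$ for $\HH^*_\fS$, and put $q=p^{\nu+1}$. The construction depends on a large integer $M$. A statement holds \emph{in low degrees} if it holds in a range of degrees which tends to infinity with $M$.
\end{nota}

\subsection{A blow-up}
Abelian schemes over $\OO_{K_m}$ are projective. Choose a Segre embedding $\iota\colon Z\times\PP^M\to\PP^{M'}$. Take $M'\geqslant M$ so large that every component of $Z'=Z\times\PP^M$ has codimension at least $M$ under the closed immersion
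\[
(f,\iota)\colon Z'\longrightarrow P'=P\times\PP^{M'} .
\]
Let $\eta$ be the hyperplane class of $\PP^{M'}$. In low degrees, the projective bundle formula identifies $\HH^*(P')\to\HH^*(Z')$ with the map $\HH^*(P)[\eta]\to\HH^*(Z)[\eta]$ induced by $f^*$.

Let $Y$ be the blow-up of $P'$ along $Z'$, let $\Theta$ be the exceptional divisor, and put $x=c_1(\OO(\Theta))$.

\begin{lem}\label{lem:blowup}
In low degrees, $\HH^j(Y)$ is free, and the dual of $x\colon\HH^j(Y)\to\HH^{j+2}(Y)$ has cokernel
\[
\textstyle\bigoplus_{l\geqslant0}\coker\big(f_*\colon\HH_{j-2l}(Z)\to\HH_{j-2l}(P)\big).
\]
\end{lem}
\begin{proof}
The blow-up square gives an exact triangle
\[
\RG_\fS(P')\to\RG_\fS(Y)\oplus\RG_\fS(Z')\to\RG_\fS(\Theta).
\]
Indeed, by (P1) this reduces to the blow-up formula for the Hodge cohomology of the special fibre \cite[Chapitre IV, Section 1]{Gro}.

We now work in low degrees. The local cohomology of a vector bundle on $P'_k$ along $Z'_k$ vanishes in degrees below $M$. So Lemma \ref{lem:hodge} gives $\HH^*(P')\simeq\HH^*(P'\smallsetminus Z')$. Restriction to $Y\smallsetminus\Theta$ is therefore a ring retraction $\HH^*(Y)\to\HH^*(P')$, and it kills $x$. Let $\mc J$ be its kernel, so that $\HH^*(Y)=\HH^*(P')\oplus\mc J$. By the triangle, restriction to $\Theta$ identifies $\mc J$ with $\HH^*(\Theta)/\HH^*(Z')$. Since $\HH^*(\Theta)=\HH^*(Z')[x]$, it follows that $\HH^*(Y)$ is free.

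Multiplication by $x$ maps $\HH^*(Y)$ into the direct summand $\mc J$. It also maps $\HH^j(\Theta)$ isomorphically onto $\HH^{j+2}(\Theta)/\HH^{j+2}(Z')$. Under these identifications, $x\colon\HH^j(Y)\to\mc J^{j+2}$ becomes the restriction map $\HH^j(Y)\to\HH^j(\Theta)$. That map is the direct sum of $\HH^j(P')\to\HH^j(Z')$ and an isomorphism from $\mc J^j$ onto a complement of $\HH^j(Z')$. The claim follows by dualising.
\end{proof}

\subsection{A torsor under the multiplicative group}
Put
\[
B=Y\times\PP^M\times\PP^M,\qquad\mc L=\OO(\Theta)\boxtimes\OO(q)\boxtimes\OO(-q),
\]
and let $U\to B$ be the $\mathbb G_m$-torsor attached to $\mc L$. It serves as a quasi-projective substitute for a projective bundle over the gerbe of $q$-th roots of $\OO(\Theta)$.

\begin{prop}\label{prop:torsor}
In low degrees, $\HH^j(U)$ is the cokernel of an injective map $\Phi_j$ of finite free $\fS$-modules. The dual map $\Phi_j^\vee$ is surjective for $j<n+2$, and has cokernel $N^{(m)}$ for $j=n+2$.
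\end{prop}
\begin{proof}
For $t>0$ and $a<M$, Bott's formula gives $\HH^a(\PP^M_k,\Omega^b(-t))=0$. For $l\neq0$, the bundle $\mc L^l$ is negative on one of the two factors $\PP^M$. By the K\"unneth formula,
\begin{equation}\label{eq:bott}
\HH^a(B_k,\Omega^b\otimes\mc L^l)=0\qquad\text{for }a<M,\ l\neq0 .
\end{equation}
Let $U_+$ and $U_-$ be the total spaces of $\mc L$ and $\mc L^{-1}$. The Hodge cohomology of their special fibres is graded by the action of $\mathbb G_m$. The part of weight zero is the Hodge cohomology of $B_k$, and the other parts vanish in degrees below $M$ by \eqref{eq:bott}. By Lemma \ref{lem:hodge}, restriction to the zero section gives $\HH^*(U_\pm)\simeq\HH^*(B)$ in low degrees.

The schemes $U_\pm$ cover $\PP(\OO\oplus\mc L)$ and intersect in $U$. The cohomology of this bundle is free over $\HH^*(B)$ on $1$ and the tautological class. The latter restricts to $0$ on one zero section and to $\pm c_1(\mc L)$ on the other. In low degrees, the Mayer--Vietoris sequence thus reduces to
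\[
\HH^{j-2}(B)\xrightarrow{\Phi_j}\HH^j(B)\longrightarrow\HH^j(U)\longrightarrow\HH^{j-1}(B)\xrightarrow{\Phi_{j+1}}\HH^{j+1}(B).
\]
Here $\HH^*(B)=\HH^*(Y)[\eta_1,\eta_2]$, and $\Phi_j$ is multiplication by $c_1(\mc L)=x+q(\eta_1-\eta_2)$. Looking at the highest power of $\eta_1$, we see that $\Phi_j$ is injective. So $\HH^j(U)=\coker\Phi_j$.

By Lemma \ref{lem:blowup} and Proposition \ref{prop:morphism}, the dual of $x\colon\HH^{j-2}(B)\to\HH^j(B)$ is surjective for $j<n+2$ and has cokernel $N^{(m)}$ for $j=n+2$. Since $\Phi_j\equiv x\bmod p^{\nu+1}$, Lemma \ref{lem:perturb} gives the same for $\Phi_j^\vee$.
\end{proof}

\subsection{Cutting down to a projective scheme}

\begin{prop}\label{prop:lefschetz}
There is a smooth projective $\OO_{K_m}$-scheme $X\subseteq U$, with geometrically connected fibres of dimension $M$, such that $\HH^*(U)\to\HH^*(X)$ is an isomorphism in low degrees.
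\end{prop}
\begin{proof}
Consider the relative join of two Veronese embeddings,
\[
\overline U=\Proj_Y\bigoplus_{\alpha,\beta\geqslant0}\OO(\alpha\Theta)\otimes\Sym^{q\alpha}(\OO^{M+1})\otimes\Sym^{q\beta}(\OO^{M+1}),
\]
where the grading is by $\alpha+\beta$. It is projective, and $U$ is the complement in it of two copies of $Y\times\PP^M$. On the special fibre, the boundary thus has dimension at most $\dim U_k-M-1$. Fix a projective embedding of $\overline U$. We shall cut by hypersurfaces one at a time, keeping $U$ smooth and preserving this bound on the boundary.

The punctured affine cone over $U_k$ is smooth, and its complement in its closure has codimension at least $M+1$. By Grothendieck's finiteness theorem \cite[Expos\'e VIII, Corollaire 2.3]{SGA2}, the graded module $\bigoplus_{t\in\Z}\HH^a(U_k,\Omega^b(t))$ is finitely generated over the homogeneous coordinate ring for $a<M$. Hence
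\begin{equation}\label{eq:vanishing}
\HH^a(U_k,\Omega^b(-t))=0\qquad\text{for }a<M\text{ and }t\gg0 .
\end{equation}
By \cite[Theorem 1.2]{Poo}, there is a hypersurface over $k$, of arbitrarily large degree $t$, which meets $U_k$ transversally and avoids a chosen closed point on each component of the boundary. Lift its equation to $\OO_{K_m}$, and let $U'\subseteq\overline U{}'$ be the resulting sections of $U\subseteq\overline U$. The bound on the boundary holds for them.

On the special fibres we have exact sequences
\[
0\to\Omega^b_U(-t)\to\Omega^b_U\to\Omega^b_U|_{U'}\to0,\qquad
0\to\Omega^{b-1}_{U'}(-t)\to\Omega^b_U|_{U'}\to\Omega^b_{U'}\to0 .
\]
Using \eqref{eq:vanishing} and induction on $b$, we get $\HH^a(U'_k,\Omega^b(-lt))=0$ for $l\geqslant1$ and $a+b<M-1$. The same sequences then show that $\HH^a(U_k,\Omega^b)\to\HH^a(U'_k,\Omega^b)$ is bijective for $a+b<M-1$. This range is the same at every step.

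We stop when the special fibre has dimension $M$, and call the resulting closed subscheme $X\subseteq\overline U$. Its special fibre misses the boundary and is a transversal intersection in $U_k$. By properness, $X$ lies in $U$ and is smooth. Lemma \ref{lem:hodge} gives the isomorphism in low degrees. Finally $\HH^0(X_k,\OO)=\HH^0(U_k,\OO)=k$ by \eqref{eq:bott}, so the fibres are geometrically connected.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
Let $m$ be as in Notation \ref{nota:m}, and put $i=n+2$. Take $M$ so large that Propositions \ref{prop:torsor} and \ref{prop:lefschetz} apply in degrees $\leqslant i+2$. In these degrees $\HH^j(X)=\coker\Phi_j$ has projective dimension at most one.

The ring $\fS$ has global dimension two. So, for $j\leqslant i$ and any specialisation $V$, the universal coefficient spectral sequence gives
\[
0\to\coker(\Phi_j\otimes V)\to\HH^j_V(X)\to\ker(\Phi_{j+1}\otimes V)\to0 .
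\]
The last term is torsion-free. A matrix over $V$ has the same elementary divisors as its transpose, so $\HH^j_V(X)_\tors\simeq\coker(\Phi_j^\vee)\otimes V$. This is zero for $j<i$, and it is $N^{(m)}\otimes V$ for $j=i$.

In the same way, Poincar\'e duality gives an exact sequence
\[
0\to\Ext^1_\fS(\HH^i(X),\fS)\to\HH^{2\delta+1-i}(X)\to\Hom_\fS(\HH^{i-1}(X),\fS)\to0 ,
\]
where $\delta=M$. The first term is $\coker\Phi_i^\vee\simeq N^{(m)}$, and the last is torsion-free. This proves Theorem \ref{thm:C}, and with it Theorem \ref{thm:A}. \qed

\appendix
\section{Some invariant theory for the general linear group}\label{app}

This appendix proves the result on presentations used in Proposition \ref{prop:morphism}. It does not depend on the rest of the article.

\begin{nota}
Let $\Lambda$ be a free $\Z_p$-module of rank $h$, let $G=\GL(\Lambda)$, and let $\mc R$ be the coordinate ring of $\End(\Lambda)^w$. A \emph{representation} is a $G$-module which is finitely generated over $\Z_p$, and a \emph{lattice} is a representation which is free. It has \emph{degree} $b$ if the centre acts through the $b$-th power. A \emph{word} is a possibly empty product of the $w$ universal endomorphisms of $\Lambda\otimes\mc R$.
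\end{nota}

\begin{prop}\label{prop:tensor}
Let $\mc M$ be a finitely generated $G$-equivariant $\mc R$-module on which the centre acts trivially. For some $n\geqslant1$ there is a presentation of $\mc R$-modules
\[
(\Lambda^{\otimes n}\otimes\mc R)^{r_1}\to(\Lambda^{\otimes n}\otimes\mc R)^{r_0}\to\mc M\to0
\]
in which each entry is a linear combination of maps $\tau\circ(g_1\otimes\dots\otimes g_n)$. Here $\tau$ is a permutation, the $g_l$ are words, and the coefficients lie in the $\Z_p$-algebra generated by the traces of words.
\end{prop}

Call a lattice $T$ of degree $b$ \emph{tensorial} if, for all $l\gg0$, the twist $T\otimes\det^l$ is a direct summand of a finite sum of copies of $\Lambda^{\otimes(b+hl)}$. Tensor products of tensorial lattices are tensorial.

We use the theory of tilting modules over $\overline\F_p$ (see \cite[Chapter II.E]{Jan}). These are the modules $T$ such that both $T$ and $T^\vee$ are filtered by induced modules $\nabla(\lambda)$. They include the tensor powers of the standard module, and $\Ext^1$ vanishes between any two of them. Let $\lambda$ be a partition of $n$ with at most $h$ parts, in which no non-zero part occurs $p$ or more times. Then the indecomposable tilting module $T(\lambda)$ is a direct summand of the $n$-th tensor power (see \cite[Section 4.2]{Erd}).

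\begin{lem}\label{lem:quotient}
Every representation of degree $0$ is a quotient of a tensorial lattice of degree $0$.
\end{lem}
\begin{proof}
We first give a criterion. Let $T$ be a lattice of degree $b$ such that $T\otimes\overline\F_p$ is a sum of modules $T(\lambda)$ with each $\lambda$ strictly decreasing. We claim that $T$ is tensorial. After twisting by a large power of $\det$, each $\lambda$ is a partition with distinct parts. So the identity of $T\otimes\overline\F_p$ is a sum of maps which factor through the tensor power. This is a linear condition, and it therefore holds over $\F_p$.

If $T_1$ and $T_2$ are lattices with tilting reductions, then $\Ext^1_G(T_1,T_2)$ is finitely generated over $\Z_p$ (see \cite[Chapter II.B]{Jan}). Its reduction modulo $p$ embeds in $\Ext^1_{G_{\F_p}}(T_1/p,T_2/p)=0$. So it vanishes, and every map $T_1/p\to T_2/p$ lifts. Lifting the maps above, we obtain an automorphism of $T$ which factors through a sum of tensor powers. This proves the claim.

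By \cite[Section 2.2]{Ser68}, every representation is a quotient of a lattice. So it suffices to treat a lattice $L$ of degree $0$. Put $\rho=(h-1,\dots,1,0)$. Choose $s$ so large that $(p^s-1)\rho\pm\mu$ is strictly decreasing for every weight $\mu$ of $L$. Let $\mathrm{St}$ be the lattice induced from the weight $(p^s-1)\rho$. Its reduction is the Steinberg module, which is simple, tilting, and self-dual up to a power of $\det$.

By the tensor identity and Kempf's vanishing theorem, the reduction of $L\otimes\mathrm{St}$ is filtered by the modules $\nabla((p^s-1)\rho+\mu)$. The same argument applies to $L^\vee$. So this reduction is tilting, and the highest weights of its indecomposable summands are strictly decreasing. By the criterion, $L\otimes\mathrm{St}$ and $\mathrm{St}^\vee$ are tensorial. Their tensor product has degree $0$ and surjects onto $L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tensor}]
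Every $G$-module is the union of its subrepresentations. By Lemma \ref{lem:quotient}, there is thus an equivariant surjection $T_0\otimes\mc R\to\mc M$ with $T_0$ tensorial of degree $0$. Let $\widetilde{\mc R}$ be the tensor algebra on the dual of $\End(\Lambda)^w$, which surjects onto $\mc R$. Choose a subrepresentation of $T_0\otimes\widetilde{\mc R}$ whose image generates the kernel of $T_0\otimes\mc R\to\mc M$. Write it as a quotient of a tensorial lattice $T_1$ of degree $0$.

Twist by $\det^l$ for a large $l$, which does not change the underlying $\mc R$-modules, and put $n=hl$. Then $T_0$ and $T_1$ become direct summands of sums of copies of $\Lambda^{\otimes n}$. Extend the map $T_1\to T_0\otimes\widetilde{\mc R}$ by zero on a complement of $T_1$. Add, as further relations, the projector onto a complement of $T_0$. We obtain a presentation of $\mc M$ of the required shape. Each entry is a sum of terms obtained by evaluating a $G$-map
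\[
\Lambda^{\otimes n}\longrightarrow\Lambda^{\otimes n}\otimes(\End(\Lambda)^\vee)^{\otimes j}
\]
on a $j$-tuple $(y_1,\dots,y_j)$ of universal endomorphisms.

By the trace pairing, such a map is an element of $\End_G(\Lambda^{\otimes(n+j)})$. By the first fundamental theorem \cite[Theorem 4.1]{DP}, it is a $\Z_p$-linear combination of permutations $\sigma$. The value of $\sigma$ on $(y_1,\dots,y_j)$ is the partial trace, over the last $j$ factors, of $\sigma\circ(1\otimes y_1\otimes\dots\otimes y_j)$. The cycles of $\sigma$ contained in the last $j$ letters contribute traces of words. The remaining cycles contribute a map $\tau\circ(g_1\otimes\dots\otimes g_n)$.
\end{proof}

\end{document}
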